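\documentclass[DIV=13]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hol}{\mathbf M}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\BB}{BB}

\title{Polynomial foliations with finitely many limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a polynomial foliation of general type that has one limit cycle on a non-algebraic leaf has infinitely many homologically independent limit cycles. There is no genericity assumption, and the singular points are arbitrary. Consequently, a real planar polynomial vector field with a non-algebraic limit cycle has infinitely many independent complex ones, unless it is birational to a Riccati equation. Among the foliations of $\CC P^2$ of degree at least two with reduced non-degenerate singular points, exactly the logarithmic ones have finitely many independent limit cycles.
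\end{abstract}

\tableofcontents

\section{Introduction}

A polynomial vector field
\begin{equation}\label{vf}
\dot x=P(x,y),\qquad \dot y=Q(x,y)
\end{equation}
with complex time defines a singular foliation of $\CC^2$, which extends to $\CC P^2$. Let $\mathcal A_n$ be the space of such foliations with $\deg P,\deg Q\leqslant n$. More generally, an \emph{algebraic foliation} will mean a singular holomorphic foliation of a smooth projective surface, or its restriction to a Zariski open subset. A leaf is \emph{algebraic} if it lies in an algebraic curve.

\begin{definition}
A \emph{limit cycle} is a free homotopy class of loops in a leaf whose holonomy is not the identity. Limit cycles are \emph{homologically independent} if those lying on any one leaf $L$ are linearly independent in $H_1(L)$. We call a foliation \emph{cycle-finite} if it has no infinite set of homologically independent limit cycles.
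\end{definition}

Petrovskii and Landis hoped to bound the number of real limit cycles by counting independent complex ones, see \cite{Il02}. Ilyashenko discovered that generically the latter number is infinite. His genericity assumptions were relaxed by Shcherbakov, Rosales-Gonz\'alez and Ortiz-Bobadilla, and then by Goncharuk and Kudryashov.

\begin{theorem*}[\cite{Il78,SRO98,GK15}]
For $n\geqslant2$, the cycle-finite foliations lie in a nowhere dense real analytic subset of $\mathcal A_n$.
\end{theorem*}

\begin{theorem*}[\cite{GK17}]
Suppose that a separatrix of a complex hyperbolic singular point returns to a linearizing bidisc at a point off the two local separatrices. Then the foliation is not cycle-finite.
\end{theorem*}

These results give sufficient conditions. They start from a rich monodromy group at infinity, or from a contraction together with a return. We ask which foliations are actually cycle-finite.

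A foliation is \emph{of general type} if its canonical bundle is big after reduction of singularities. The remaining foliations are classified \cite{McQ08,Br02,Br03}. Up to birational equivalence, they are fibrations, finite quotients of foliations generated by global holomorphic vector fields, and turbulent, Riccati or Hilbert modular foliations.

\begin{maintheorem*}
Let $\F$ be an algebraic foliation of general type. Suppose that it has a non-algebraic leaf $L$ such that
\begin{enumerate}
\item[a)] $L$ carries a limit cycle, or
\item[b)] $H_1(L)$ has finite rank.
\end{enumerate}
Then $\F$ has infinitely many homologically independent limit cycles.
\end{maintheorem*}

By the Darboux--Jouanolou theorem, only finitely many algebraic leaves carry limit cycles. So a foliation of general type is cycle-finite \emph{if and only if} all its limit cycles lie on algebraic curves.

\begin{corollary}\label{cor-real}
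Suppose that an algebraic foliation has a limit cycle with holonomy of infinite order on a non-algebraic leaf. Then it has infinitely many homologically independent limit cycles, or it is birational to a Riccati foliation. This applies to every real system \eqref{vf} with a real limit cycle that does not lie on an algebraic curve.
\end{corollary}

The exception is necessary. For irrational $\lambda$, the linear equation $xy'=(\lambda+x+1/x)y+1$ has exactly one single-valued solution on $\CC^*$, and it is not a Laurent polynomial. Its graph is the only non-algebraic leaf with holonomy.

\begin{corollary}\label{cor-log}
Let $\F$ be a foliation of $\CC P^2$ of degree $d\geqslant2$. Suppose that its singular points are non-degenerate, and no ratio of eigenvalues is a positive rational number. Then $\F$ is cycle-finite if and only if it is logarithmic, i.e., given by a form $\sum\lambda_j\,df_j/f_j$ with polynomial $f_j$. In particular, $\F$ is not cycle-finite if, in addition, no ratio equals $-1$.
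\end{corollary}

Here the line at infinity may or may not be invariant, and nothing is assumed about its monodromy.

Unlike \cite{GK15}, we do not control the position or the multipliers of the cycles, and they may all lie on one leaf. Anosov's conjecture, that for a generic foliation the non-algebraic leaves are discs except for countably many cylinders, remains open. Item b) shows that if all non-algebraic leaves of a foliation of general type are discs or cylinders, and such leaves exist, then infinitely many of them are cylinders.

\section{Preliminaries}

\subsection{The nef model and the Poincar\'e metric}

We use \cite{Br02} as a reference for this subsection. By blowing up singular points and contracting invariant curves, a foliation of general type can be brought to McQuillan's \emph{nef model}. This is a foliation $\F$ of a projective surface $Y$ with finitely many cyclic quotient points, at which $\F$ is regular in the local covering chart. Its singular points are reduced: each is either a saddle-node, or non-degenerate with ratio of eigenvalues outside $\mathbb Q_{>0}$. The canonical class $K_\F$ is nef, and $K_\F^2>0$.

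The leaves are orbifolds. Their universal covers, homotopies and holonomy are understood in the orbifold sense, while $H_1$ refers to the underlying surface. A leaf is \emph{parabolic} if it is covered by $\CC$, and \emph{hyperbolic} if it is covered by the hyperbolic plane $\HH$.

\begin{theorem*}[Brunella, McQuillan; {\cite{Br03,McQ98}, \cite[\S8]{Br02}}]
For a nef foliation of general type, the union $E$ of the singular points and the parabolic leaves is a proper algebraic subset of $Y$. The leaves in $U=Y\smallsetminus E$ are hyperbolic, and their Poincar\'e metric is continuous on $U$.
\end{theorem*}

Let $E_0$ be the union of the singular points of $\F$ and the curves $C$ with $K_\F\cdot C=0$. By the Hodge index theorem, the intersection form on these curves is negative definite. By Grauert's theorem, there is a contraction $Y\to Z$ to a normal complex surface that sends $E_0$ to a finite set. These curves are invariant, since a non-invariant curve satisfies $(K_\F+C)\cdot C\geqslant0$.

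If $C$ is the closure of an algebraic leaf $L$, then $K_\F\cdot C$ equals $-\chi_{\mathrm{orb}}(L)$ plus a positive term for each saddle-node whose weak separatrix lies in $C$. Hence $E_0\subset E$, and every leaf in $E\smallsetminus E_0$ contains the weak separatrix of a saddle-node.

It suffices to prove Main Theorem for the nef model. Indeed, apart from finitely many algebraic leaves, each of its leaves contains a leaf of the original foliation as the complement of a closed discrete set. Assumptions a) and b) pass to the larger leaf. Independent limit cycles can be moved into the smaller leaves and remain independent there.

\subsection{Returns and broken geodesics}

Let $\Delta\subset U$ be a small cross-section away from the quotient points. We trivialize the tangent bundle of $\F$ over $\Delta$, so that directions at different points can be compared. A \emph{return} is a leafwise homotopy class $\sigma$ of paths with fixed ends on $\Delta$. It extends uniquely to a continuous family of returns starting at nearby points, and this family defines the holonomy map $\Hol_\sigma$. We represent returns by geodesic segments.

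The normalized universal coverings $\phi_z\colon\HH\to L_z$ depend continuously on $z\in\Delta$. To see this, lift a ball in the universal cover of $L_{z_0}$ to the nearby leaves. The lifts can be taken holomorphic near the center, and they are locally bi-Lipschitz with constants tending to $1$ as $z\to z_0$. Read through $\phi_z$, they converge to a local isometry that fixes the base vector, that is, to the identity. Consequently:
\begin{itemize}
\item the length and the two end directions of a non-trivial return are continuous in families;
\item returns of bounded length with ends in a compact part of $\Delta$ form a compact set, and the lengths of the non-trivial ones are bounded away from zero.
\end{itemize}

We need the following standard facts of hyperbolic geometry.

\begin{lemma}\label{broken}
For each $\alpha\in(0,1)$ there is $R=R(\alpha)$ with the following properties. Consider a finite or infinite broken geodesic in $\HH$ with edges of length at least $R$ and angles between adjacent edges at least $\alpha$. Then its ends are distinct. The geodesic joining them passes within $R$ of every vertex, and at a finite end it makes an angle less than $\alpha/10$ with the adjacent edge. Moreover, a geodesic segment at distance at least $R$ from a point is seen from that point at an angle less than $\alpha/10$.
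\end{lemma}

We call such broken geodesics \emph{$\alpha$-straight}. If a closed broken geodesic in a leaf is $\alpha$-straight, then its vertices lie within $R(\alpha)$ of a closed geodesic.

\subsection{Dulac maps}\label{dulac}

Consider a saddle, that is, a non-degenerate singular point with negative real ratio, and cross-sections to its separatrices. The leaves passing near the saddle define a \emph{Dulac map} between the cross-sections. On a sufficiently narrow sector around any direction, this map is defined and univalent near $t=0$, and is asymptotic to $ct^{\kappa}$ with $c\neq0$, $\kappa>0$.

A saddle-node with a convergent weak separatrix has a similar map from the weak side to the strong side. Let $k+1$ be its multiplicity, let $x$ be a suitable coordinate on a cross-section to the strong separatrix, and put $w=1/(kx^k)$. By sectorial normalization, the Dulac map is again univalent near zero on narrow sectors. This map and a generator $f$ of the local holonomy of the strong separatrix satisfy
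\begin{equation}\label{saddle-node}
w=(1+o(1))\log(1/t),\qquad f\colon w\mapsto w+2\pi i+o(1).
\end{equation}
In particular, $f$ is tangent to the identity and $f\neq\id$. See \cite{MM80,MR82,IYa07}.

\section{Plan of the proof of Main Theorem}

From here to the end of Section~\ref{sec-schottky}, we assume that the nef model $\F$ is cycle-finite. Let $P(R)$ be the set of points of hyperbolic leaves with non-trivial holonomy that lie within $R$ of a closed geodesic of their leaf.

\begin{lemma}\label{finite}
Only finitely many leaves have non-trivial holonomy, and each of them has finite topological type. For every $R$, the set $P(R)$ meets a compact part of a cross-section in a finite set.
\end{lemma}

\begin{proof}
A group is generated by the complement of any proper subgroup. So if a leaf $L$ carries a limit cycle, then its limit cycles span $H_1(L)$. Hence the sum of the ranks of $H_1(L)$ over such leaves is finite. Such a leaf can have rank zero only if it contains one of the finitely many quotient points. This proves the first assertion.

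Closed geodesics lie in the convex core of the leaf, and the $R$-neighborhood of the core is the union of a compact set and cusps. Deep parts of cusps contain very short loops, so they miss a compact part of the cross-section. A compact subset of a leaf meets this part in finitely many points.
\end{proof}

Thus assumption a) implies assumption b), and we must rule out a non-algebraic leaf of finite type. We shall use such a leaf to construct a closed geodesic that contradicts Lemma~\ref{finite}.

\subsection{Step 1: a minimal set}

A \emph{minimal set} is a non-empty union of leaves $M\subset U$, closed in $U$, in which every leaf is dense. A leaf has \emph{faithful holonomy} if each of its non-contractible loops is a limit cycle.

\begin{lemma}\label{minimal}
Suppose that $\F$ has a non-algebraic leaf of finite type. Then there is a minimal set $M$ such that
\begin{enumerate}
\item[a)] all leaves of $M$ have faithful holonomy;
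\item[b)] the image of every half-plane in the universal cover of a leaf of $M$ meets every open cross-section that meets $M$.
\end{enumerate}
\end{lemma}

\subsection{Step 2: fixed points of maps close to the identity}

Put $\DD_r=\{|z|<r\}$ and $\DD=\DD_1$. Let $a,b\colon\DD\to\CC$ be univalent. A word in $a^{\pm1},b^{\pm1}$ is \emph{defined} at a point if its letters can be applied one by one without leaving $\DD$. Put
\[
a_0=a,\quad b_0=b,\qquad a_{k+1}=[a_k,b_k],\quad b_{k+1}=[a_k^{-1},b_k].
\]
The words $a_1$ and $b_1$ do not commute in the free group, so they generate a free subgroup of rank two. By induction, all the words $a_k$ are non-trivial.

\begin{lemma}\label{holder}
There is $\varepsilon>0$ with the following property. If $|a-\id|\leqslant\varepsilon$ and $|b-\id|\leqslant\varepsilon$ on $\DD$, then all the words $a_k$ are defined on $\DD_{1/2}$. If, moreover, none of them is the identity map of $\DD_{1/2}$, then some word has an isolated fixed point.
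\end{lemma}

This is a local holomorphic analogue of H\"older's theorem on free actions on the line. For unsolvable groups of germs, fixed points near the origin were found in \cite{N94,BLL97,SRO98}. Here neither a common fixed point nor a contraction is given.

\subsection{Step 3: a Schottky pair}

\begin{definition}
Two continuous families of returns $a,b$ over a disc $B$ form an \emph{$\alpha$-Schottky pair} if their lengths are at least $R(\alpha)$, and at each point of $B$ the initial directions of $a,a^{-1},b,b^{-1}$ differ pairwise by at least $\alpha$, whenever they are defined.
\end{definition}

For such a pair, a reduced word gives an $\alpha$-straight broken geodesic. We use the same letters for the returns and for their holonomy maps.

\begin{lemma}\label{schottky}
Suppose that $M$ is as in Lemma~\ref{minimal}. Then for some $\alpha$ there is an $\alpha$-Schottky pair over a round disc $B$ disjoint from $P(R(\alpha))$ which, after rescaling $B$ to $\DD$, satisfies all the assumptions of Lemma~\ref{holder}.
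\end{lemma}

\begin{proof}[Proof of Main Theorem]
Suppose that $\F$ is cycle-finite and has a non-algebraic leaf of finite type. By Lemmas \ref{minimal}--\ref{schottky}, some word in the Schottky pair has an isolated fixed point. After reduction and conjugation, we may assume that the word is cyclically reduced. We get a closed $\alpha$-straight broken geodesic with vertices in $B$ and with non-trivial holonomy. Its vertices belong to $P(R(\alpha))$, a contradiction.
\end{proof}

\section{Construction of the minimal set}

\subsection{Pairs of contractions}

The next lemma is a variant of the independence criteria of \cite{GK15,GK17}.

\begin{lemma}\label{horseshoe}
There is no disc $B$ in a cross-section with two univalent holonomy maps $f_1,f_2\colon\overline B\to B$, given by continuous families of paths, whose images are disjoint.
\end{lemma}

\begin{proof}
In this proof, lengths are measured in a Hermitian metric on $Y$. Suppose that such maps exist. Each primitive cyclic word $\omega$ in $f_1,f_2$ has an attracting periodic orbit, and so gives a limit cycle $c_\omega$. These loops lie in a compact set free of singular points, and consist of arcs of bounded length with vertices in $B$. A vertex determines its backward itinerary, hence the cyclic word. Therefore a compact subset of a leaf meets only finitely many $c_\omega$.

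By Lemma~\ref{finite}, a sequence of these loops goes to infinity in one annular end of one leaf. They are non-contractible in this annulus. By Hopf's chord theorem \cite{Ho37}, applied in the universal cover of the annulus, each of them has a subarc which is a loop winding exactly once. The multipliers of these subloops take at most two values. The derivative of the holonomy decays exponentially along $c_\omega$, so the subloops have bounded length.

A subsequence of the subloops converges to a loop. Its holonomy has infinitely many fixed points accumulating at the base point, so it is the identity. Then the subloops have trivial holonomy, and so do the loops $c_\omega$, which are their multiples. This is a contradiction.
\end{proof}

\subsection{Leaves near the parabolic set}

We say that a union of leaves $A$ \emph{accumulates} on a leaf $S$ if it meets a cross-section centered on $S$ in points $t\neq0$ arbitrarily close to $0$.

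\begin{lemma}\label{weak}
There is a finite list of hyperbolic leaves, each having a non-identical holonomy germ tangent to the identity, with the following property. If $A\subset U$ is a union of leaves whose closure meets $E\smallsetminus E_0$, then $A$ accumulates on a leaf from this list.
\end{lemma}

\begin{proof}
Call a germ \emph{resonant} if it has infinite order and its multiplier is a root of unity. The set $A$ accumulates on the weak separatrix of a saddle-node $p_0$. Applying the Dulac map, we see that it accumulates on the leaf $L_1$ containing the strong separatrix. The holonomy of $L_1$ around $p_0$ is resonant.

Suppose that we have reached a leaf $L_j$ through a puncture at $p_{j-1}$ with resonant holonomy. If $L_j$ is hyperbolic, we add it to the list and stop. Otherwise $L_j$ is $\CC^*$, or $\CC$ with two orbifold points of order two.

If $L_j=\CC^*$, then the holonomy around its other puncture $p_j$ is resonant too. So $p_j$ is a saddle with rational ratio, or a saddle-node. If it is a saddle, or a saddle-node for which $L_j$ is weak, we pass to the other separatrix $L_{j+1}$. The set $A$ accumulates on it. Its holonomy is again resonant, since a saddle with periodic holonomy has a first integral \cite{MM80}. It remains to show that this process can neither get stuck nor go on forever.

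It gets stuck if $L_j$ has no second puncture, or is the strong separatrix of a saddle-node there. Let $C_i,\dots,C_j$ be the closures of the leaves visited since the last passage through a saddle-node. They form a chain, and $K_\F\cdot C_l=0$ for each of them. The Camacho--Sad index of a strong separatrix is zero, and the two indices at a saddle are negative and mutually inverse. Put $m_i=1$ and $m_{l+1}=-m_l\CS(C_l,p_l)$. The Camacho--Sad formula shows that $\sum m_lC_l$ is orthogonal to each $C_l$. This contradicts negative definiteness on $E_0$.

If the process goes on forever, then it returns to $p_0$, because there are finitely many separatrices and each step determines the previous one. Take a cross-section to the strong separatrix of $p_0$, with the coordinate $w$ from \eqref{saddle-node}. Let $\Phi$ be the composition of the Dulac maps and regular holonomies around the resulting polycycle. The last factor is the Dulac map of $p_0$. By Section~\ref{dulac}, $\Phi$ is univalent near infinity in a narrow sector around the positive imaginary axis, and there
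\[
\Phi(w)\to\infty,\qquad \arg\Phi(w)\to0,\qquad \Phi(w)=O(\log|w|).
\]
Let $B=\{|w-iW|<\kappa W\}$, where $\kappa$ is small and $W\to\infty$. Choose integers $n,n'$ with $2\pi n\sim W$ and $2\pi n'\sim(1+\kappa/2)W$. The maps $f^n\circ\Phi$ and $f^{n'}\circ\Phi$ send $\overline B$ into $o(W)$-neighborhoods of $iW$ and $i(1+\kappa/2)W$, respectively. This contradicts Lemma~\ref{horseshoe}.
\end{proof}

\begin{lemma}\label{halfplane}
There is a compact set $K\subset Y\smallsetminus E_0$ that meets the image of every half-plane in the universal cover of every hyperbolic leaf.
\end{lemma}

\begin{proof}
In $Z$, surround the points of the image of $E_0$ by neighborhoods whose closures are disjoint and embedded in affine spaces. Let $K$ be the complement of their union.

A half-plane missing $K$ is mapped to one of these neighborhoods by a bounded holomorphic map. By Fatou's theorem, this map has a radial limit at almost every point of the ideal boundary arc. The limit cannot lie in $Y\smallsetminus E_0$. Otherwise the ray would eventually stay in a flow box, hence in one plaque, and would be bounded in $\HH$. So the limit is almost everywhere the center of the neighborhood. By the Riesz uniqueness theorem the map is constant, which is absurd.
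\end{proof}

\subsection{Proof of Lemma \ref{minimal}}

Let $L$ be a non-algebraic leaf of finite type. It is hyperbolic. Let $\Lambda$ be the set of limits in $U$ of sequences that leave every compact subset of $L$. It is a union of leaves, closed in $U$.

The set $\Lambda$ is not empty. If $\overline L$ meets $E\smallsetminus E_0$, this follows from Lemma~\ref{weak}. Otherwise $\Lambda=\varnothing$ would mean that $L$ is properly embedded in $Y\smallsetminus E_0$. By the Remmert--Stein theorem its closure in $Z$ would be a compact curve, so $L$ would be algebraic.

The leaves of $\Lambda$ have faithful holonomy. Indeed, a non-contractible loop with trivial holonomy would lift to geodesic loops in $L$ whose base points go to infinity and whose lengths have a finite positive limit. But in each end of $L$ the injectivity radius tends either to zero or to infinity. The first case is impossible near a point of a cross-section, and the second one contradicts the existence of these loops.

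Consider a decreasing chain of non-empty unions of leaves, closed in $U$. If the closure of some member misses $E\smallsetminus E_0$, then from that member on the intersections with $K$ are compact and non-empty. Otherwise every member contains a leaf from the finite list of Lemma~\ref{weak}. In both cases the chain has a non-empty intersection. By Zorn's lemma, $\Lambda$ contains a minimal set $M$, and a) holds.

Suppose that $\overline M$ meets $E\smallsetminus E_0$. Then $M$ accumulates on a leaf $S$ from the list. This leaf lies in $M$ and is dense in it, so it accumulates on itself. Let $f\neq\id$ be a holonomy germ of $S$ tangent to the identity, and let $g$ be a holonomy germ with $g(0)\neq0$ small. After replacing $f$ by $f^{-1}$ if necessary, $g(0)$ lies in an attracting petal of $f$. On a small closed disc around $0$, the univalent maps $f^n\circ g$ omit $0$ and converge to $0$. Two of them contradict Lemma~\ref{horseshoe}.

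Thus $M\cap K$ is compact. If an open cross-section meets $M$, then by minimality and compactness all points of $M\cap K$ lie within some leafwise distance $R_1$ of it. Any half-plane contains a half-plane at distance greater than $R_1$ from its boundary. Applying Lemma~\ref{halfplane} to the latter, we get b).\qed

\section{Construction of the Schottky pair}\label{sec-schottky}

Here we prove Lemma~\ref{schottky}. We use the following observation twice. Suppose that a Schottky pair is $\varepsilon$-close to the identity on a rescaled disc centered at a point of $M$. Then no $a_k$ is the identity map. Indeed, by Lemma~\ref{broken} the word $a_k$ gives a non-trivial return at the center, and the leaves of $M$ have faithful holonomy.

\subsection{A leaf with a non-elementary group}

Suppose that the Fuchsian group of some leaf of $M$ is non-elementary. Its commutator subgroup contains two hyperbolic elements with no common fixed point. Their high powers give an $\alpha$-Schottky pair $a,b$ on a small cross-section centered on this leaf, for some $\alpha$. The maps $a,b$ are tangent to the identity at $0$.

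For small $r$, they are $\varepsilon$-close to the identity after rescaling both on $\DD_r$ and on the disc $B$ with center $r/4$ and radius $r/8$. By the observation, no $a_k$ is the identity on $\DD_{r/2}$, hence on any open subset of $B$. By Lemma~\ref{finite}, $B$ misses $P(R(\alpha))$ for small $r$. This proves the lemma in this case.

\subsection{A tree of returns}

Now suppose that all leaves of $M$ have elementary groups. Put $\alpha=1/2$, $R=R(\alpha)$ and $\eta=1/100$. Going far enough in a leaf, we find a point $z_0\in M\smallsetminus P(R)$ with injectivity radius greater than $R$. Take a cross-section $\Delta\ni z_0$ so small that it misses $P(R)$ and all its non-trivial returns are longer than $R$. Take a smaller disc $\Delta'\Subset\Delta$ around $z_0$.

Every angle in $\HH$ contains a half-plane. So, by Lemma~\ref{minimal}, at each point of $M\cap\overline{\Delta'}$ the initial directions of the returns that end in $\Delta'$ are dense. By compactness, there are finitely many continuous families of returns ending in $\Delta'$, and a number $r_0>0$, with the following properties:
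\begin{itemize}
\item for each $z\in M\cap\overline{\Delta'}$ and each direction $\theta$, some family is defined on the $r_0$-neighborhood of $z$, and all its initial directions are $\eta$-close to $\theta$;
\item in each family, both end directions vary by less than $\eta$;
\item the holonomy maps are univalent, and $\log\Hol'$ and its derivative are bounded.
\end{itemize}

We grow a tree from $z_0$. Suppose that we arrive at a vertex with direction $\theta$; at the root, $\theta$ is arbitrary. We attach four returns from our families, chosen for the directions $\theta\pm\frac12$ and $\theta\pm\frac32$. All vertices lie in $M\cap\Delta'$. Every path without backtracking in this tree is $\alpha$-straight, and it remains so when continued within the same families.

Consider a segment of a branch, traversed in either direction, with vertices $y_0,\dots,y_n$. Let $D_m$ be the modulus of the derivative of the holonomy from $y_0$ to $y_m$. Induction on $m$ gives the usual \emph{distortion estimate}: if $s=r\sum_mD_m$ is small, then the segment can be continued over the disc of radius $r$ around $y_0$, and on this disc the logarithms of the derivatives of all its partial holonomies vary by $O(s)$.

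\subsection{The derivatives are subexponential}

The following closing argument is classical, cf.\ \cite{BLM92}.

\begin{lemma}\label{subexp}
We have $\log D_n=o(n)$ uniformly over all segments of branches.
\end{lemma}

\begin{proof}
Suppose not. Reversing the segments if necessary, we find $\chi>0$ and arbitrarily long segments with $D_n\leqslant e^{-2\chi n}$. By Pliss' lemma \cite{Pl72}, a proportion of the indices $i$, bounded below independently of $n$, satisfy $D_j/D_i\leqslant e^{-\chi(j-i)}$ for all $j>i$. For these $i$, the holonomy from $y_i$ to $y_j$ is defined on a disc of fixed radius $r$, and its derivative there is at most $2e^{-\chi(j-i)}$.

For large $n$ we can choose two such indices $i<j<n$ so that $j-i$ is large, $|y_i-y_j|<r/2$, and the edges leaving $y_i$ and $y_j$ belong to the same family. The holonomy from $y_i$ to $y_j$ then contracts this disc into itself. Its fixed point gives a closed $\alpha$-straight broken geodesic with non-trivial holonomy. This contradicts $\Delta\cap P(R)=\varnothing$.
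\end{proof}

\subsection{Choice of four branches}

Exponentially many paths with subexponential derivatives produce maps close to the identity. A similar comparison of entropy and contraction appears in \cite{DDK25}.

Let $n$ be large. By Lemma~\ref{subexp}, $|\log D_m|\leqslant2\eta n$ on all segments with at most $n$ edges. So their holonomies are defined on discs of radius $e^{-3\eta n}$, with distortion $1+o(1)$.

Sort the $4^n$ branches of length $n$ by their endpoint, up to $e^{-9\eta n}$, and by the logarithm of the derivative of their holonomy in $\CC/2\pi i\mathbb Z$, up to $1/n$. There are $O(n^3e^{18\eta n})$ classes, so one class contains at least $3.3^n$ branches.

Call a vertex \emph{heavy} if at least $n^2$ branches of this class pass through it. If no vertex had four heavy children, there would be at most $3^n$ heavy vertices, and at most $4n^2\,3^n$ branches in the class. So some vertex $x$ has four heavy children. Choose $n^2$ branches of the class through each child, and call their parts after $x$ \emph{tails}.

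Let $B$ be the disc with center $x$ and radius $r=e^{-6\eta n}$, and let $2B$ be the concentric disc of twice that radius. For two tails $\tau,\tau'$, the map $\Hol_{\tau'}^{-1}\circ\Hol_\tau$ is defined on $2B$. Its derivative is $1+o(1)$, and it moves $x$ by $O(e^{-7\eta n})=o(r)$. Thus after rescaling it tends to the identity as $n\to\infty$. It remains to control the directions of the corresponding returns.

For $z\in2B$, follow $\tau$ from $z$ and then $\tau'$ backwards. Lift this path to $\HH$, and let $\tilde z$, $p$, $\tilde z'$ be its start, turning point and end. Let $\ell$ bound the lengths in our families. We call the ordered pair $(\tau,\tau')$ \emph{bad} if, for some $z\in2B$, the point $\tilde z'$ is within $2R+\ell$ of a vertex of the lift of $\tau$.

\begin{lemma}
For each tail $\tau$, there are $O(n)$ tails $\tau'$ such that $(\tau,\tau')$ is bad.
\end{lemma}

\begin{proof}
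Let $\sigma$ be the return of length at most $2R+\ell$ from the $m$-th vertex of $\tau$ to $\tilde z'$. Then $\sigma$ followed by $\tau'$ is the same return as the part of $\tau$ after its $m$-th vertex.

By compactness, $\sigma$ belongs to one of finitely many families that do not depend on $n$. For large $n$, this family can be taken to be defined on the whole image of $2B$ at the $m$-th vertex, which is exponentially small. Equality of returns is an open condition by uniqueness of continuation. It is also closed, since non-trivial returns are longer than $R$. So the equality holds for $z=x$ as well.

Thus $m$ and the family of $\sigma$ determine the return given by $\tau'$, together with its starting point. By Lemma~\ref{broken}, distinct tails continued to the same starting point give distinct returns. So these data determine $\tau'$.
\end{proof}

There are $O(n^3)$ bad pairs in total, while any two children give $n^4$ pairs. So we can choose tails $\tau_1,\dots,\tau_4$ through the four children such that no pair $(\tau_i,\tau_j)$, $i\neq j$, is bad. Let $a$ be $\tau_1$ followed by $\tau_2$ backwards, and let $b$ be $\tau_3$ followed by $\tau_4$ backwards.

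Consider $a$. Each point of the geodesic $[\tilde z',p]$ is within $R+\ell$ of a vertex of $\tau_2$. Since $(\tau_2,\tau_1)$ is not bad, this geodesic is at distance at least $R$ from $\tilde z$. By Lemma~\ref{broken}, the direction of $[\tilde z,\tilde z']$ is within $\alpha/10$ of that of $[\tilde z,p]$, hence within $\alpha/5$ of the first edge of $\tau_1$. Likewise, the initial directions of $a^{-1},b,b^{-1}$ are within $\alpha/5$ of the first edges of $\tau_2,\tau_3,\tau_4$.

These four directions differ pairwise by at least $1-2\eta-2\alpha/5>\alpha$. The returns are non-trivial, hence longer than $R$. So $a,b$ is an $\alpha$-Schottky pair over $B\subset\Delta$. Since $x\in M$, the observation at the start of this section completes the proof of Lemma~\ref{schottky}.\qed

\section{Construction of fixed points}

Here we prove Lemma~\ref{holder}. Assuming that there are no isolated fixed points, we bound a sequence of commutators from above and from below, and the two bounds contradict each other.

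\subsection{Commutators and Harnack's inequality}

We start with the estimate of Ghys \cite{Gh93}, see also \cite{LR03}. If two maps are $\delta$-close to the identity on $\DD_r$, and $s\geqslant10\delta$, then the commutators of these maps and their inverses are defined on $\DD_{r-s}$ and are $C\delta^2/s$-close to the identity there. Apply it with $s=2^{-k-3}$ at the $k$-th step. For small $\varepsilon$, the words $a_k^{\pm1},b_k^{\pm1}$ are then defined on $\DD_{1/2}$ and are $4^{-k}\varepsilon$-close to the identity. Moreover, when $a_k$ is applied to $0$ letter by letter, all the intermediate points lie in $\DD_{5\varepsilon}$.

Assume that no $a_k$ is the identity, and no word has an isolated fixed point. For a word $f$ defined on $\DD_r$, the displacement $v_f=f-\id$ then vanishes either everywhere or nowhere. If $0<|v_f|<1$, Harnack's inequality for $-\log|v_f|$ gives
\begin{equation}\label{harnack}
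|v_f(z)|=|v_f(0)|^{1+O(|z|/r)},\qquad |z|\leqslant r/2.
\end{equation}

Let $\rho$ be a small absolute constant, chosen at the end, and let $\varepsilon=\rho/1000$. Write $g^c=c^{-1}\circ g\circ c$. For large $k$, put $g_0=a_k$. For $j=0,\dots,9$, let $g_{j+1}$ be whichever of $[g_j,g_j^a]$ and $[g_j,g_j^b]$ moves $0$ farther. These words are defined on $\DD_{1/3}$ and tend to the identity as $k\to\infty$. Put
\[
\delta_j=|g_j(0)|=e^{-N_j}.
\]

Below, the constants in exponents $O(\rho)$ are absolute. Multiplicative constants may depend on $\rho$; for large $k$ they are absorbed into factors $\delta_j^{O(\rho)}$. By \eqref{harnack}, the conjugates of $g_j$ by words of length at most two have displacements of modulus $\delta_j^{1+O(\rho)}$ on $\DD_{4\rho}$. In particular, $\delta_{j+1}\leqslant\delta_j^{2-O(\rho)}\leqslant\delta_0$.

\subsection{The upper bound}

\begin{lemma}\label{upper}
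If $\delta_j>0$, then $\delta_{j+2}\leqslant\delta_j^{4.1-O(\rho)}$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_j$. We have $g_{j+2}=[[h_1,h_2],[h_3,h_4]]$, where the $h_i$ are conjugates of $g_j$ by words of length at most two. Let $v_i$ be their displacements.

There are indices $p,q$ such that $v_i(0)=s_iv_p(0)+t_iv_q(0)$ for all $i$, with $s_i,t_i\in[-1,1]$. Indeed, take the pair spanning the largest area, or the longest vector if all four are collinear. We claim that
\begin{equation}\label{plane}
v_i=s_iv_p+t_iv_q+O(\delta^{1.1-O(\rho)})\quad\text{on }\DD_{4\rho}.
\end{equation}

By \eqref{harnack}, there is an absolute constant $r_1$ such that $|v_i|\leqslant\delta^{0.9}$ on $\DD_{r_1}$. We take $\rho$ much smaller than $r_1$. Put $m=\lfloor\delta^{-0.1}\rfloor$. The word $f=h_i^{-m}\circ h_p^{\lfloor ms_i\rfloor}\circ h_q^{\lfloor mt_i\rfloor}$ is defined on $\DD_{r_1/2}$. Its displacement is the sum of the displacements of its factors, up to $O(m^2\delta^{1.8})=O(\delta^{1.6})$. So on $\DD_{4\rho}$
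\[
v_f=m(s_iv_p+t_iv_q-v_i)+O(\delta^{1-O(\rho)}).
\]
Hence $|v_f(0)|\leqslant\delta^{1-O(\rho)}$. By \eqref{harnack}, a bound of the same form holds on $\DD_{4\rho}$. Dividing by $m$, we get \eqref{plane}.

Regard the displacements as vector fields. By the Cauchy estimates, the displacement of $g_{j+2}$ at $0$ is $\pm[[v_1,v_2],[v_3,v_4]](0)+O(\delta^{5-O(\rho)})$. This double bracket vanishes for any four linear combinations of $v_p$ and $v_q$, since both inner brackets are then constant multiples of $[v_p,v_q]$. Now \eqref{plane} gives the required bound.
\end{proof}

\subsection{The lower bound}

For a map $h$ close to the identity, write $h^*\varphi=\varphi\circ h$, and put
\[
\mathcal D_h=\sum_{m=1}^{6}\frac{(-1)^{m-1}}m\,(h^*-1)^m,\qquad u_h=\mathcal D_hz.
\]
This is an interpolating vector field for $h$, cf.\ \cite{GV18}. If $|v_h|\leqslant\delta$ on a disc, and $\varphi$ is bounded and holomorphic there, then on any smaller disc
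\begin{equation}\label{derivation}
u_h=v_h+O(\delta^2),\qquad \mathcal D_h\varphi=u_h\varphi'+O(\delta^7\sup|\varphi|).
\end{equation}
To get the second formula, replace $h$ by $h_t=\id+tv_h/\delta$. As a formal series in $t$, the logarithm of the automorphism $h_t^*$ is a derivation. So $\mathcal D_{h_t}\varphi-u_{h_t}\varphi'$ vanishes to order seven at $t=0$. It is holomorphic and bounded by $C\sup|\varphi|$ on a fixed disc in $t$, and the Schwarz lemma applies.

\begin{lemma}\label{lower}
There is an absolute constant $A$ such that $\delta_{j+1}\geqslant\delta_0^2\,\delta_j^{2+A\rho}$ for large $k$.
\end{lemma}

\begin{proof}
We take $A\rho\leqslant1$. By induction on $j$, we may assume that $\delta=\delta_j>0$ and $N_j=O(N_0)$. Put $g=g_j$, $u=u_g$ and $\mu=\delta_0^2\delta^{2+A\rho}$. Then $\mu\geqslant\delta^5$. Suppose that $\delta_{j+1}<\mu$.

Let $c\in\{a,b\}$ and $h=g^c$. By \eqref{harnack}, $g$ and $h$ commute up to $\mu\delta^{-O(\rho)}$ on $\DD_{4\rho}$. The operators $\mathcal D_g,\mathcal D_h$ are polynomials in $g^*,h^*$, so $(\mathcal D_g\mathcal D_h-\mathcal D_h\mathcal D_g)z$ obeys a bound of the same form. By \eqref{derivation}, so does $uu_h'-u_hu'$ on $\DD_{2\rho}$. Also by \eqref{derivation},
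\[
u_h=(\mathcal D_gc^{-1})\circ c=\frac{u\circ c}{c'}+O(\delta^{7-O(\rho)}).
\]
Both $u$ and $u\circ c$ have modulus $\delta^{1+O(\rho)}$ on $\DD_{2\rho}$. Therefore, on $\DD_\rho$,
\[
\left|\left(\frac{c'u}{u\circ c}\right)'\right|\leqslant\mu\,\delta^{-2-O(\rho)}=\delta_0^2\,\delta^{A\rho-O(\rho)}.
\]

Consider the function $w(z)=\int_0^z\frac{u(0)}{u(\zeta)}\,d\zeta$. We have $|w'|=\delta^{O(\rho)}$ and $(w\circ c)'/w'=c'u/(u\circ c)$. Integrating, we get
\[
w\circ c=T_c\circ w+O(\delta_0^2\delta^{A\rho-O(\rho)}),
\]
where $T_c$ is an affine map with $|T_c'|=\delta^{O(\rho)}$. The same holds for $c^{-1}$, with $T_c^{-1}$.

The affine group is metabelian, so the words $a_2$ and $b_2$, of $16$ letters each, become trivial in it. Hence, if $A$ is large enough, the maps $a_2^{\pm1},b_2^{\pm1}$ change $w$ by $o(\delta_0^2)$ on $\DD_{\rho/2}$.

Now $g_0=a_k$ is a product of fewer than $4^k$ of these maps, and $\delta_0\leqslant4^{-k}$. Thus $w(g_0(0))=o(\delta_0)$. On the other hand, $u'/u=O(N_j)$ on $\DD_\rho$, and $N_j\delta_0\to0$. So $w'=1+o(1)$ for $|z|\leqslant\delta_0$, and $|w(g_0(0))|\sim\delta_0$. This is a contradiction.
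\end{proof}

\begin{proof}[Proof of Lemma \ref{holder}]
By Lemma~\ref{lower}, all $N_j$ are finite. For small $\rho$, Lemmas \ref{upper} and \ref{lower} give
\[
4.09\,N_j\leqslant N_{j+2}\leqslant4.01\,N_j+7N_0,\qquad 0\leqslant j\leqslant8.
\]
Hence $N_8\leqslant88N_0$. But the left inequality gives $N_8\geqslant4^4N_0$, a contradiction.
\end{proof}

\section{Proofs of the corollaries}

\begin{note}
The proof of Main Theorem also applies to Hilbert modular foliations. For them $U=(\HH\times\HH)/\Gamma$, the leafwise Poincar\'e metric is continuous, and $E=Y\smallsetminus U$ is a contractible union of cusps \cite[\S9]{Br02}. We take $E_0=E$, and Lemma~\ref{weak} becomes vacuous.
\end{note}

\begin{proof}[Proof of Corollary \ref{cor-real}]
Foliations of general type and Hilbert modular foliations are covered above. We go through the rest of the classification.

Fibrations have only algebraic leaves. The holonomy of a non-algebraic leaf of a turbulent foliation consists of automorphisms of an elliptic curve with a fixed point, so it is finite. By the list in \cite[\S5]{Br02}, a foliation generated by a global holomorphic vector field is given by a closed rational $1$-form. Its non-algebraic leaves have trivial holonomy, so in a finite quotient their holonomy germs have finite order. Only Riccati foliations remain.

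Finally, the Poincar\'e map of a real limit cycle is increasing and is not the identity. Hence it has infinite order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-log}]
A logarithmic foliation has trivial holonomy outside the curve of zeros and poles of its defining form. So it is cycle-finite.

Conversely, let $\F$ be cycle-finite. Its singular points are reduced and $K_\F=\mathcal O(d-1)$, so it is of general type. Each singular point has exactly two separatrices, with Camacho--Sad indices $\lambda$ and $1/\lambda$. By Main Theorem, a non-algebraic separatrix has trivial holonomy. So its index is an integer, which is negative by our assumption.

Every invariant algebraic curve contains a singular point. Hence the union $D$ of these curves is a nodal curve of some degree $m\geqslant0$. The Baum--Bott, Camacho--Sad and G\'omez-Mont--Seade--Verjovsky formulas \cite{Br00} state that
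\[
\sum_p\BB_p=(d+2)^2,\qquad\sum_p\CS_p(D)=m^2,\qquad\sum_pZ_p(D)=m(d+2-m).
\]
Here $\BB_p=\lambda+1/\lambda+2$. At a node of $D$ we have $Z_p=0$ and $\CS_p=\BB_p$. At a singular point of $\F$ where $D$ is smooth, $Z_p=1$ and $\CS_p$ is the index of the separatrix lying in $D$. It follows that
\[
(d+2-m)^2=\sum_p\bigl(\BB_p-2Z_p(D)-\CS_p(D)\bigr).
\]

A node of $D$ contributes zero to this sum. So does a singular point outside $D$, because $\lambda=-1$ there. Any other singular point contributes the index of its non-algebraic separatrix, which is negative. The left-hand side is non-negative, so there are no points of the last kind, and $m=d+2$. A foliation of degree $d$ with a nodal invariant curve of degree $d+2$ is logarithmic \cite{CL91}.

Finally, $\F$ has $d^2+d+1$ singular points, while $D$ has at most $(d+1)(d+2)/2$ nodes. For $d\geqslant2$, some singular point therefore lies outside $D$, and its ratio is $-1$.
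\end{proof}

\end{document}
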